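\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,fullpage,enumerate}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{remark}[equation]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Lcal}{\mathcal{L}}
\newcommand{\Hcal}{\mathcal{H}}
\newcommand{\Mcal}{\mathcal{M}}
\newcommand{\Tcal}{\mathcal{T}}
\newcommand{\sech}{\operatorname{sech}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\eps}{\varepsilon}

\title{Stacked Clifford tori: an explicit range of existence\\ and the sharp lattice threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}

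\begin{document}

\begin{abstract}
Wiygul constructed embedded minimal surfaces in the round $3$-sphere resembling $N$ Clifford tori joined by tunnels over $k\times\ell$ rectangular lattices, for $N$ and $k/\ell$ fixed and $k$ beyond an unspecified threshold. We prove that such surfaces exist whenever $k,\ell\ge 9N$, and more generally whenever $k>\sqrt2N$ and $\ell$ exceeds an explicit bound. The constant $\sqrt2$ is optimal for every $N$: along a sequence of distinct lattices there are surfaces of this type converging to the Clifford torus with multiplicity $N$ if and only if eventually $\min\{k,\ell\}>\sqrt2N$. When $N$ is allowed to grow, convergence to the torus forces $k\ell/N^2\to\infty$ and $\liminf\min\{k,\ell\}/N\ge\sqrt2$, and these conditions are sufficient once the last inequality is strict.
\end{abstract}

\maketitle

\section{Introduction}

In \cite{W} Wiygul produced, for every $N\ge2$, closed embedded minimal surfaces in $\Sph^3$ that look like $N$ parallel copies of the Clifford torus $\T$, consecutive copies being joined by catenoidal tunnels at the sites of a $k\times\ell$ rectangular lattice. (Our $k$ and $\ell$ are his $km$ and $\ell m$.) His gluing construction extends the doublings over square lattices of Kapouleas and Yang \cite{KY}, which have min-max counterparts in \cite{KMN}. One first fixes $N$ and the ratio $k/\ell$, and the lattice must then be finer than a threshold which depends on both in an unknown way.

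More is known when $N=2$. Kapouleas and McGrath doubled $\T$ over $k\times\ell$ lattices for every $k\ge3$ and all $\ell$ large in terms of $k$ \cite[Theorem 6.18]{KM1}, and later along torus knots \cite{KM2}. Ketover \cite{Ke} obtained doublings along torus knots by min-max in lens spaces and excluded certain configurations by a Jacobi field argument. For doublings in generic metrics see Chu and Stern \cite{ChS}. For general $N$, Pigazzini \cite{Pi}, in his proof of Yau's eigenvalue conjecture for Wiygul's surfaces, points out that the threshold is neither effective nor uniform in $N$, and that the formulas of \cite{W} formally suggest the joint regime $k\ell/N^2\to\infty$. In this article we give an explicit threshold, linear in $N$ and independent of $k/\ell$, and we show how far it can be lowered for surfaces near $\T$.

Parametrize the complement of the two axes of $\T$ in $\Sph^3\subset\mathbb C^2$ by $(e^{ix}\sin z,e^{iy}\cos z)$ with $0<z<\pi/2$, so that $\T=\{z=\pi/4\}$. The reflections through $x=0$, $x=\pi/k$, $y=0$, and $y=\pi/\ell$ generate a group $D_k\times D_\ell$. Take $N$ of the tori $\{z=\mathrm{const}\}$, ordered by $z$. Join the $i$th to the next by thin tubes about the images under the group of the line $(x,y)=(0,0)$ if $i$ is odd, and of the line $(x,y)=(\pi/k,\pi/\ell)$ if $i$ is even. We call the result the \emph{model surface}. It has genus $k\ell(N-1)+1$.

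\begin{definition}[Stackings]
An \emph{$(N,k,\ell)$-stacking} is a closed embedded minimal surface which is $D_k\times D_\ell$-equivariantly isotopic to the model surface in the complement of the axes. We always assume $N\ge2$ and $1\le k\le\ell$.
\end{definition}

\begin{theorem}[Existence]\label{A}
Suppose that $\delta:=1-\sqrt2N/k$ is positive and that
\begin{equation}\label{cond}
\delta\,k\ell\ \ge\ 20N^2\left(3+\log\frac1\delta\right).
\end{equation}
Then there is an $(N,k,\ell)$-stacking lying within distance $\frac{\sqrt{2k\ell}}{N}\exp\left(-\frac{\delta k\ell}{9N^2}\right)$ of $\T$. In particular $(N,k,\ell)$-stackings exist for all $N\ge2$ and all $k,\ell\ge9N$.
\end{theorem}

\begin{theorem}[Sharpness]\label{B}
Let $(N_j,k_j,\ell_j)$ be any sequence. If there are $(N_j,k_j,\ell_j)$-stackings $\Sigma_j$ whose maximal distance from $\T$ tends to $0$, then
\[
\liminf_{j\to\infty}\frac{k_j}{N_j}\ge\sqrt2,\qquad \frac{k_j\ell_j}{N_j^2}\to\infty,\qquad\text{and}\qquad\frac{\operatorname{area}\Sigma_j}{N_j}\to2\pi^2 .
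\]
Conversely, if $\liminf k_j/N_j>\sqrt2$ and $k_j\ell_j/N_j^2\to\infty$, then such $\Sigma_j$ exist for all large $j$.
\end{theorem}

For fixed $N$ there is no borderline case, since $\sqrt2$ is irrational.

\begin{cor}[The admissible lattices]\label{C}
Fix $N\ge2$ and distinct pairs $(k_j,\ell_j)$. There are $(N,k_j,\ell_j)$-stackings, defined for large $j$ and converging as varifolds to $\T$ with multiplicity $N$, if and only if $k_j>\sqrt2N$ for all large $j$.
\end{cor}

For $N=2$ this is the condition $k\ge3$ of \cite{KM1}. For $N=3,4,5$ it reads $k\ge5,6,8$.

We describe the argument briefly. A stacking meets a chamber of the group in a free boundary minimal disc, and such discs make sense when $k$ and $\ell$ are real. We deform the chamber from a very thin one to the given one and follow the solutions by degree theory, in the manner of White \cite{Wh2}. Two facts make this possible.

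The first is an explicit gap estimate: under \eqref{cond} a solution that is moderately close to $\T$ is exponentially close. It comes from a Sturm comparison for the vertical flux, which is the source of the constant $\sqrt2$, and from a differential inequality on the tunnels modeled on Carleman's method for harmonic functions. The second is that in a very thin chamber all solutions close to $\T$ are nondegenerate and have the same index $N$. Their contributions to the degree therefore cannot cancel, and Wiygul's theorem supplies at least one of them. From \cite{W} we use only this consequence of its main theorem:
\begin{equation}\label{input}
\parbox{0.85\textwidth}{\emph{for each $N\ge2$ there is $c>0$ such that for every large integer $m$ there is an $(N,m,m)$-stacking within distance $e^{-cm^2}$ of $\T$.}}
\end{equation}

\begin{remark}[What remains open]
We do not determine every triple $(N,k,\ell)$ admitting a stacking. The constants $20$ and $9$ are not optimized, and Theorem \ref{B} says nothing about stackings that stay a definite distance from $\T$ somewhere.
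\end{remark}

\subsection*{Outline of the presentation}
Section 2 describes the part of a stacking in one chamber. Section 3 proves the gap estimate. Section 4 determines the geometry of all stackings close to $\T$ and proves the first half of Theorem \ref{B}. Section 5 computes the index. Section 6 carries out the deformation and completes the proofs.

\section{Stackings in a chamber}

\subsection*{Real lattice parameters}
Let $1\le k\le\ell$ be real numbers and put
\[
\alpha:=\pi/k,\qquad\beta:=\pi/\ell,\qquad a:=\alpha/\sqrt2,\qquad b:=\beta/\sqrt2,\qquad\zeta:=z-\pi/4 .
\]
Give $M:=(\R/2\alpha\Z)\times(\R/2\beta\Z)\times(0,\pi/2)$ the metric $\sin^2z\,dx^2+\cos^2z\,dy^2+dz^2$, of constant curvature $1$. Let $\Gamma$ be the group generated by $x\mapsto-x$ and $y\mapsto-y$. The model surface makes sense in $M$, where it has genus $N$ and separates. From now on a \emph{stacking} is an embedded minimal surface $\Sigma\subset M$ which is $\Gamma$-equivariantly isotopic to the model. When $k$ and $\ell$ are integers these are exactly the quotients by $\Z_k\times\Z_\ell$ of the stackings of Section 1.

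The chamber $\{0\le x\le\alpha,\ 0\le y\le\beta\}$ has faces $X_0=\{x=0\}$, $X_1=\{x=\alpha\}$, $Y_0=\{y=0\}$, $Y_1=\{y=\beta\}$, and edges $E_{ij}=X_i\cap Y_j$. The part $P$ of $\Sigma$ in the chamber meets the faces orthogonally. From the model we read off that $P$ is a disc with $2N+2$ corners: $N$ on $E_{01}$, $N$ on $E_{10}$, and two \emph{terminal} corners on $E_{00}\cup E_{11}$, belonging to the first and last tori. The terminal corners divide $\partial P$ into a \emph{left arc} in $X_0\cup Y_1$ and a \emph{right arc} in $X_1\cup Y_0$. The arcs between consecutive corners are called \emph{$X$-sides} or \emph{$Y$-sides}, according to the face containing them. There are $N+1$ $Y$-sides, and two of them join $X_0$ to $X_1$.

Let $n_x,n_y,n_z$ be the components of a unit normal $\nu$ in the orthonormal frame $e_x,e_y,e_z$ of coordinate directions. The ambient Hessian of $z$ is $\cot z\,e_x\otimes e_x-\tan z\,e_y\otimes e_y$, so on $\Sigma$
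\begin{equation}\label{lap}
\Delta z=-2\tan(2\zeta)\,n_z^2+\cot z\,n_y^2-\tan z\,n_x^2,\qquad|\nabla z|^2=n_x^2+n_y^2 .
\end{equation}
In particular $\max\zeta\ge0\ge\min\zeta$. We define the \emph{height} $h$ and the quantity $B$ by
\[
h:=\max_Pz-\min_Pz,\qquad B:=\int_Pn_z^2,
\]
so that $\max|\zeta|\le h\le2\max|\zeta|$. Since $\partial_x$ and $\partial_y$ are Killing fields, $J_x:=n_x\sin z$ and $J_y:=n_y\cos z$ lie in the kernel of the Jacobi operator $\Lcal:=\Delta+|A|^2+2$, and for constants $x_0,y_0$
\begin{equation}\label{div}
\dv(\cos^2z\,\nabla y)=0,\qquad\dv_\Sigma\bigl((x-x_0)\partial_x+(y-y_0)\partial_y\bigr)=1+n_z^2 .
\end{equation}

\subsection*{The conjugate coordinate}
By \eqref{div} there is a function $s$ on the disc $P$ with $ds=\pm\cos^2z\,{*dy}$. It is constant on each $X$-side, and on $Y$-sides $|ds|=\cos z\,dl$, where $dl$ is arclength. We normalize $s$ to vanish at the first terminal corner and to be nondecreasing from there along both the left and the right arc. Its value at the other terminal corner is
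\[
\Lambda:=\int_{P\cap Y_0}\cos z\,dl=\int_{P\cap Y_1}\cos z\,dl .
\]

\begin{lemma}[The conjugate coordinate]\label{conj}
For every stacking the following hold.
\begin{enumerate}[(i)]
\item Neither $x$ nor $y$ has a critical point in the interior of $P$.
\item For all but finitely many $c\in(0,\Lambda)$ the set $\{s=c\}$ is an arc along which $y$ increases from $0$ to $\beta$. The map $(y,s)$ carries the measure $d\mu:=(1-n_y^2)\,dA$ to Lebesgue measure on $[0,\beta]\times[0,\Lambda]$. In particular $B\le\beta\Lambda$.
\item If $k$ and $\ell$ are integers, then $\Lambda\le\pi\max_P\cos z$.
\end{enumerate}
\end{lemma}

\begin{proof}
Item (i) is Rad\'o's argument. Since $\dv(\sec^2z\,\nabla s)=0$, we have $0\le s\le\Lambda$, and every component of $\{s>c\}$ or $\{s<c\}$ reaches $\partial P$. Each of these sets meets $\partial P$ in an arc, so each is connected. At an interior critical point with value $c$ the two sets would alternate in at least four sectors, contrary to the Jordan curve theorem. Thus $s$, and with it $y$, has no interior critical point. The same proof applies to $x$.

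If $c$ is not a value of $s$ on an $X$-side, then $\{s=c\}$ is a compact curve with exactly two boundary points, one on $Y_0$ and one on $Y_1$. It is tangent to $\nabla y\neq0$, so it has no closed component. Also $|\nabla y|^2=(1-n_y^2)\sec^2z$ and $|\nabla s|^2=(1-n_y^2)\cos^2z$, whence $|dy\wedge ds|=d\mu$. This proves (ii).

For (iii) we use the theorem of Choi and Wang \cite{CW} that the first nonzero eigenvalue of the Laplacian on a closed embedded minimal surface in $\Sph^3$ is at least $1$. Extend $\varphi=\cos(\pi s/\Lambda)$ by reflection. By (ii), $\int_P(\varphi-c)^2\ge\beta\Lambda/2$ for every constant $c$, while $\int_P|\nabla\varphi|^2\le(\pi/\Lambda)^2(\max\cos^2z)\,\beta\Lambda/2$.
\end{proof}

\subsection*{Monotone stackings}
We call a stacking \emph{monotone} if, for one choice of $\nu$, we have $n_x>0$ where $0<x<\alpha$ and $n_y>0$ where $0<y<\beta$. In Section 4 we will see that every stacking in $\Sph^3$ close enough to $\T$ is monotone. Write $\gamma_z$ for the level set in $P$ at level $z$.

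\begin{lemma}[Level sets of a monotone stacking]\label{mono}
For a monotone stacking the following hold.
\begin{enumerate}[(i)]
\item The extremes of $z$ are attained at the terminal corners, $z$ is strictly increasing along the left and right arcs, and every intermediate $\gamma_z$ is a single arc from the left arc to the right arc.
\item $\Lambda\le N\alpha/2+h$.
\item In the coordinates $(y,s)$ the function $z$ is increasing in $s$, possibly with jumps.
\end{enumerate}
\end{lemma}

\begin{proof}
Critical points of $z$ can occur only at corners. So $z$ is strictly monotone on each side, $\nabla z$ being tangent to the sides. Near a corner $P$ is a graph $z=u(x,y)$ with $u_x$ and $u_y$ of the same sign, so $z$ remains monotone through the corners on $E_{01}\cup E_{10}$. Next, $P$ separates the chamber, and every segment in the $x$ or $y$ direction crosses $P$ in the same sense, hence at most once. Therefore $\gamma_z$ is the graph of a decreasing function $y(x)$ over an interval. This proves (i).

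Consider a critical point of $x$ in the interior of a side in $Y_1$. There $\nu=e_x$, and $\Sigma$ is locally a graph $x=u(y,z)$ with $du=0$ and $u_{zz}+\sec^2z\,u_{yy}=0$ at the point. The Hopf lemma for $J_y$ gives $u_{yy}>0$. So the point is a strict local maximum of $x$ along the side. On sides in $Y_0$ all critical points are likewise strict minima. Hence the total variation of $x$ is at most $2\alpha$ on each $Y$-side and is $\alpha$ on the two that join $X_0$ to $X_1$. Since $\cos z\,dl\le\frac12|dx|+|dz|$ on $Y$-sides, (i) gives $2\Lambda\le N\alpha+2h$.

The forms $dy\wedge dz$ and $dy\wedge ds$ vanish nowhere in the interior of $P$, and by (i) they have the same sign near the $Y$-sides. So $s$ increases with $z$ along each component of $\{y=c\}$, for $0<c<\beta$. Each $\gamma_z$ meets $\{y=c\}$ at most once, so these components are ordered by $z$. Suppose one of them has its upper end on a side in $X_0$. At higher levels $\gamma_z$ lies in $\{y<c\}$, with its left endpoint on that same side, until this endpoint returns to $y=c$ and the next component begins. The situation on $X_1$ is symmetric. As $s$ is constant on $X$-sides, each component begins with the value of $s$ at which the previous one ends, and (iii) follows.
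\end{proof}

\section{Fluxes and heights}

\subsection*{The vertical flux}
For regular values of $z$ set
\[
F(z):=\int_{\gamma_z}|\nabla z|\,dl,\qquad e(z):=\int_{\gamma_z}\frac{n_z^2}{|\nabla z|}\,dl,\qquad F_*:=\sup F .
\]
Then $\int_{\gamma_z}|\nabla z|^{-1}dl=F+e$ and $\int e\,dz=B$. In particular
\begin{equation}\label{area}
\operatorname{area}P\le B+hF_* .
\end{equation}
The flux $F(z)$ is the integral of $\Delta z$ over the part of $P$ below level $z$. So $F$ is absolutely continuous and vanishes at the extreme levels $z_\pm$, and by \eqref{lap}
\[
F'=-\psi e+gF,\qquad\text{where }\psi:=2\tan2\zeta\text{ and }-\tan z\le g(z)\le\cot z .
\]
Assume $h\le1/80$ and put $c_\pm:=\cos h\pm\sin h$. The functions $\sqrt2\sin z$, $\sqrt2\cos z$, and $\varpi(z):=\exp\int_{\pi/4}^zg$ all take values in $[c_-,c_+]$. With
\[
f:=\frac F{b\varpi},\qquad\sigma(z):=\int_{z_-}^z\frac e{b\varpi},\qquad S:=\sigma(z_+)\le\frac B{bc_-}
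\]
the equation becomes
\begin{equation}\label{ode}
f'=-\psi\sigma',\qquad f(z_\pm)=0 .
\end{equation}

\begin{lemma}[The flux is controlled by the height]\label{flux}
Every stacking with $h\le1/80$ satisfies $F_*\le1.03\,Bh$.
\end{lemma}

\begin{proof}
By \eqref{ode},
\[
f\le\min\{-\psi(z_-)\sigma,\ \psi(z_+)(S-\sigma)\}\le\tfrac S4\bigl(\psi(z_+)-\psi(z_-)\bigr)\le Sh\sec^22h .
\]
Hence $F\le(c_+/c_-)\sec^2(2h)\,Bh\le1.03\,Bh$.
\end{proof}

\subsection*{The gap estimate}
For $k>\sqrt2N$ we write
\[
\delta:=1-\frac{\sqrt2N}k,\qquad\Xi:=\frac{k\ell}{N^2}=\frac{\pi^2}{N^2\alpha\beta},\qquad h_*:=\frac{\delta(1-\delta)}{20}\le\frac1{80}.
\]

\begin{prop}[Gap estimate]\label{gap}
Let $\sqrt2N<k\le\ell$ be real. A monotone stacking with $h\le h_*$ satisfies
\begin{equation}\label{gapest}
h^2\le2\,\Xi\,e^{-\delta\Xi/4.2}.
\end{equation}
If \eqref{cond} holds, the right-hand side is less than $h_*^2$.
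\end{prop}

\begin{proof}
Note that $Na=\frac\pi2(1-\delta)$. Lemmas \ref{conj}(ii) and \ref{mono}(ii) give $B\le Nab(1+0.046\,\delta)$, and $1/c_-\le1+0.052\,\delta$. With Lemma \ref{flux} we obtain
\begin{equation}\label{prelim}
S\le\frac\pi2(1-\delta)\Bigl(1+\frac\delta9\Bigr),\qquad F_*\le\bar F:=0.6\,N\alpha\beta h\le2bh,\qquad\int(F+2e)\,dz\le1.2\,N\alpha\beta .
\end{equation}
Call a level \emph{crossing} if the ends of $\gamma_z$ lie on opposite faces, and \emph{turning} if they lie on $X_0$ and $Y_0$ or on $Y_1$ and $X_1$. Let $\Tcal$ be the set of turning levels. We bound its measure from below and from above.

\emph{Step 1: the lower bound.}
At a crossing level $\gamma_z$ has length at least $bc_-$, so $F(F+e)\ge b^2c_-^2$ by the Cauchy--Schwarz inequality. Thus $f\sigma'=Fe/(b\varpi)^2\ge(c_-^2-4h^2)/c_+^2$. On the other hand $\psi'\le4\sec^22h=4/(c_+c_-)^2$. Since $c_-^2\ge1-2h$, at crossing levels
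\[
\psi'\le\frac{4f\sigma'}{(1-2h-4h^2)^2}\le\omega^2f\sigma',\qquad\omega:=2\Bigl(1+\frac\delta9\Bigr).
\]
By \eqref{prelim} we have $\omega S/2\le\frac\pi2(1-\frac34\delta)$. Hence $\chi:=\cos\omega(\sigma-S/2)$ is positive, and its value at $z_\pm$ is at least $\sin(3\pi\delta/8)\ge0.92\,\delta$. By \eqref{ode}, $(\chi\psi+f\,\partial_\sigma\chi)'=\chi\,(\psi'-\omega^2f\sigma')$. Integration gives
\[
0.92\,\delta\cdot4h\le\int_\Tcal\psi'\,dz\le4.01\,|\Tcal|,
\]
so that $|\Tcal|\ge0.9\,\delta h$.

\emph{Step 2: the upper bound.}
Consider an interval of levels at which $\gamma_z$ joins $X_0$ to $Y_0$. (In the other case replace $x,y$ by $\alpha-x,\beta-y$.) Let $D(z)$ be the upward flux of $x\partial_x+y\partial_y$ through $\gamma_z$. This field is tangent to $X_0$ and $Y_0$, so \eqref{div} gives $D'=F+2e$.

The functions $\hat x=x\sin z$ and $\hat y=y\cos z$ are Euclidean coordinates on the level torus, and each vanishes at one end of $\gamma_z$. Apply the Cauchy--Schwarz inequality, and then Wirtinger's inequality in the parameter $\int|\nabla z|\,dl$, which ranges over an interval of length $F$:
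\[
D^2\le\Bigl(\int_{\gamma_z}|n_z|\sqrt{\hat x^2+\hat y^2}\,dl\Bigr)^2\le e\int_{\gamma_z}(\hat x^2+\hat y^2)|\nabla z|\,dl\le\frac{4F^2}{\pi^2}\,e\,(F+e)=\frac{F^2}{\pi^2}\bigl(D'^2-F^2\bigr).
\]
Therefore $D'^2\ge F^2+\pi^2D^2/F^2\ge\max\{2\pi|D|,\ \pi^2D^2/\bar F^2\}$. In terms of $u:=\pi|D|/(2\bar F^2)$ this says $|u'|\ge(\pi/\bar F)\max\{\sqrt u,u\}$. The function
\[
G(u):=\int_0^u\frac{dv}{\max\{\sqrt v,v\}}
\]
is increasing and concave, and equals $2+\log u$ for $u\ge1$. So a subinterval $I$ on which $D$ has one sign satisfies
\[
|I|\le\frac{\bar F}\pi\,G\Bigl(\frac\pi{2\bar F^2}\int_I(F+2e)\,dz\Bigr).
\]

The level switches between turning and crossing each time an end of $\gamma_z$ passes one of the $2N$ nonterminal corners. Thus $\Tcal$ consists of at most $N+1$ intervals of the above kind. On the first and the last of them $D$ vanishes at the extreme level and so has one sign. Consequently $\Tcal$ splits into at most $2N$ intervals $I$. By concavity and \eqref{prelim},
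\[
|\Tcal|\le\frac{2N\bar F}\pi\,G\Bigl(\frac{1.2\,\pi\alpha\beta}{4\bar F^2}\Bigr)\le\frac{1.2\,\pi h}\Xi\,G\Bigl(\frac{0.27\,\Xi}{h^2}\Bigr)\le\frac{1.2\,\pi h}\Xi\log\frac{2\Xi}{h^2}.
\]
Together with Step 1 this gives $\delta\Xi\le4.2\log(2\Xi/h^2)$, which is \eqref{gapest}.

\emph{Step 3: comparison with $h_*$.}
We have $(1-\delta)^2=2N^2/k^2\ge2/\Xi$. With $Y:=\delta\Xi$ it therefore suffices to check that
\[
Y-8.4\log Y>4.2\log400+16.8\log(1/\delta).
\]
The left-hand side exceeds $25.6$ at $Y=60$ and has slope at least $0.86$ from there on, while $4.2\log400<25.2$. So the inequality follows from \eqref{cond}, which says $Y\ge60+20\log(1/\delta)$.
\end{proof}

\section{Estimates of the geometry near the Clifford torus}

In this section $k$ and $\ell$ are integers, and monotonicity is not assumed. We use the coordinates $(\xi_1,\xi_2):=(x,y)/\sqrt2$ on the rectangle $R:=[0,a]\times[0,b]$. In the coordinates $(\xi_1,\xi_2,\zeta)$ the metric is Euclidean up to a factor $1+O(h)$. Let $\rho$ be the distance in $R$ to the nearest vertex and put $\hat\rho:=\min\{\rho,b\}$.

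\subsection*{Curvature and slope}

\begin{lemma}[Estimates away from the edges]\label{curv}
There is an absolute constant $C$ such that every stacking with $h\le1/80$ satisfies $|A|\le C/\hat\rho$ and
\begin{equation}\label{slope}
|\nabla z|^2\le CF_*/\hat\rho .
\end{equation}
\end{lemma}

\begin{proof}
The ball of radius $\hat\rho/4$ about a point of $P$ meets at most one of the four mirrors. So its intersection with $\Sigma$ lies in the double of the disc $P$ across one face, which has genus zero. If the curvature estimate failed, the usual point selection and rescaling would produce a connected, complete, embedded, nonflat minimal surface $\Sigma_\infty\subset\R^3$ of bounded curvature. Such a surface is proper \cite{MR}. It is a limit of multiplicity one, for otherwise it would be stable and so flat. Hence it has genus zero. By the classification of properly embedded minimal planar domains \cite{MPR}, it is a catenoid, a helicoid, or a Riemann example. In each case the Gauss map omits exactly one antipodal pair.

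This Gauss map is open, so it omits every direction omitted by the approximating surfaces. If $\Sigma_\infty$ meets no limit mirror, it omits both $\pm e_x$ and $\pm e_y$ by Lemma \ref{conj}(i), which is impossible. Otherwise it is symmetric about a limit mirror, say that of $Y_0$, and it still omits $\pm e_y$. Of the three candidates only the catenoid has a plane of symmetry orthogonal to the omitted directions. Its waist would be a limit of closed curves in $P\cap Y_0$, and there are none. This proves the first estimate.

It follows that $|\nabla^2z|\le C/\hat\rho$. If $|\nabla z|=p$ at a point on a regular level, then $|\nabla z|\ge p/2$ along an arc of that level of $\Sigma$ of length $cp\hat\rho$. Since $\Sigma$ consists of four copies of $P$, we get $cp^2\hat\rho/2\le4F_*$.
\end{proof}

\subsection*{Sheets and necks}
For the rest of the section we consider a sequence of stackings with $h\to0$. All of $N,k,\ell$ may vary, and we suppress the index. By Lemmas \ref{conj} and \ref{flux} we have $F_*\le Cbh$. Hence $r:=\sqrt{bF_*}$ satisfies $F_*/r\to0$ and $r/b\to0$.

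\begin{prop}[Sheets and necks]\label{struct}
Far enough along the sequence, $P$ is the union of $N$ sheets and $N-1$ necks with the following properties, all uniform in $i$.
\begin{enumerate}[(i)]
\item The $i$th neck is a disc of area $O(r^2)$ joining sheets $i$ and $i+1$. It lies over the quarter disc of radius $r$ about $(0,0)$ for odd $i$, and about $(a,b)$ for even $i$. The $i$th sheet is a graph $\zeta=u_i$ over $R$ minus the quarter discs of its necks. Moreover $u_i<u_{i+1}$ and $\sup|\nabla u_i|\to0$.
\item Let $\tau_i$ be the minimum of $\rho$ on the $i$th neck. After dilation by $1/\tau_i$ about a point of its edge, at height $\zeta=\zeta_i$ say, the neck converges smoothly on compact sets to a quarter of the catenoid $(\cosh t\cos\theta,\cosh t\sin\theta,t)$.
\item For fixed large $T$ let the \emph{core} $K_i$ be the part of the neck corresponding to $|t|\le T$, and let $P'$ be the complement in $P$ of the cores. Then eventually $|\nabla z|\le\eps_T$ on $P'$.
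\end{enumerate}
\end{prop}

Here and below $\eps_T$ denotes a positive number, changing from line to line, which tends to $0$ as $T\to\infty$. The symbol $o(1)$ refers to the limit along the sequence with $T$ fixed.

\begin{proof}
By \eqref{slope} the slope tends to $0$ on $\{\rho\ge\eps r\}$ for every fixed $\eps>0$. So $P\cap\{\rho\ge r\}$ consists of finitely many graphs, ordered by height, each meeting all four faces. Let $K$ be a component of the remainder, attached to the graphs along $p$ arcs. Each arc cuts off from the disc $P$ a piece containing a graph, and these pieces are disjoint. Each piece meets $\partial P$ in an arc which has its ends on $K$ and contains points of both the left and the right arc. So each piece contains a terminal corner, and $p\le2$. If $K$ lies over $(0,b)$, both ends are on the left arc, so each piece contains the whole right arc and $p=1$. The same holds over $(a,0)$.

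Apply \eqref{div} with $(x_0,y_0)$ the vertex under $K$. It shows that $K\cap\{\rho\le r'\}$ has area $O(r'^2)$ whenever the slope is small on $K\cap\{\rho\ge r'\}$. By the monotonicity formula this connected set then has diameter $O(r')$.

Suppose $p=1$. Then $K$, reflected about its edge and dilated by $1/r$, converges as a varifold to a horizontal disc of multiplicity one. By Allard's theorem $K$ is a graph with slope $o(1)$, and so it contains exactly one corner. We absorb these components into the graphs. Since $P$ has $N$ corners on $E_{01}$, there are $N$ graphs. Since $P$ is a disc, exactly $N-1$ components have $p=2$. The side joining the $i$th corner on $E_{01}$ to the next lies in $X_0$ for odd $i$ and in $Y_1$ for even $i$, and it must pass through one of these components. This proves (i).

The four reflected copies of a neck form an annulus, on which $\int|A|^2=8\pi+o(1)$ by the Gauss--Bonnet theorem. Fix a small $\eps>0$. As $n_z$ changes sign on the neck, there is an outermost point $q$ of the neck where $|\nabla z|=\eps$. Dilate by $1/\rho(q)$ about the point of the edge level with $q$. Areas are locally bounded, so by \cite{Wh1} a subsequence converges to a complete embedded minimal surface, possibly with multiplicity. The convergence is smooth except at points where at least $8\pi$ of $\int|A|^2$ concentrates. By symmetry such points off the axis would come in pairs, so there are none off the axis.

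The limit has $\int|A|^2\le8\pi$, and is therefore a union of planes or a catenoid \cite{Os}. Outside the unit cylinder it consists of two graphs, possibly coincident, which are even in $\xi_1$ and $\xi_2$. Planes would thus be horizontal, contrary to the choice of $q$. So the limit is a catenoid about the edge. It uses up all the curvature, so the convergence is smooth. This gives (ii), and (iii) follows because $\eps$ was arbitrary. Uniformity in $i$ holds because the components considered can be chosen arbitrarily in each term of the sequence.
\end{proof}

\begin{cor}[Area, lattice size, and monotonicity]\label{cons}
Along the sequence both $\operatorname{area}P$ and $B$ equal $(1+o(1))Nab$, and $k\ell/N^2\to\infty$. Eventually $k\ge2$ and the stacking is monotone.
\end{cor}

\begin{proof}
The first assertion follows from Proposition \ref{struct}(i). For the second, take the function equal to $(i+\frac12)/N$ on the $i$th neck, equal to $i/N$ on the $i$th sheet at distance at least $b/2$ from the vertices of its necks, and linear in $\log\rho$ in between. Its energy is at most $C/(N\log(b/r))$, and its squared $L^2$ distance from the constants is at least $cNab$. The Choi--Wang bound gives $N^2ab\le C/\log(b/r)\to0$. Next, Lemma \ref{conj} gives
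\begin{equation}\label{Llower}
(1-o(1))\frac{\pi N}{2k}\le\Lambda\le\frac\pi{\sqrt2}+o(1),
\end{equation}
which excludes $k=1$.

Choose $\nu$ to point away from the edge on the first core. Since $P$ separates, $\nu$ then points away from $E_{00}$ on odd cores and toward $E_{11}$ on even ones. The convergence in Proposition \ref{struct}(ii) is smooth and $J_x$ vanishes on the $X$-sides, so $J_x\ge0$ on all the cores. Thus $\varphi:=\max\{-J_x,0\}$ vanishes on the cores and on the $X$-sides. As $J_x$ satisfies the Neumann condition on the $Y$-sides, $\int|\nabla\varphi|^2=\int(|A|^2+2)\varphi^2$.

Interior estimates for graphs, with Proposition \ref{struct}(iii) applied to $T-1$, give $|A|^2+2\le5+\eps_T\rho^{-2}$ on $P'$. On each component of $P'$ regard $\varphi$ as a function on $R$, extended by zero. It vanishes for $\xi_1\in\{0,a\}$ and $(\pi/a)^2=2k^2\ge8$, so the inequalities of Wirtinger and Hardy give
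\[
\int_R\varphi^2\le\frac18\int_R(\partial_1\varphi)^2,\qquad\int_R\frac{\varphi^2}{\rho^2}\le4\int_R(\partial_1\varphi)^2 .
\]
For large $T$ this forces $\varphi=0$. By the maximum principle $J_x>0$ where $0<x<\alpha$. The same argument applies to $J_y$.
\end{proof}

\subsection*{The sharp bound}

\begin{prop}[The sharp bound for $\Lambda$]\label{sharp}
Along the sequence $\Lambda\le\pi/\sqrt8+O(h)$. Consequently $\liminf k/N\ge\sqrt2$.
\end{prop}

\begin{proof}
We may assume that $1\le\Lambda\le\pi$, that $\ell\ge2$, and that the stacking is monotone. In the coordinates of Lemma \ref{conj} put
\[
Z(s):=\frac1\beta\int_0^\beta\zeta\,dy,\qquad W(s):=-\int_0^sZ,\qquad I:=\frac1\beta\int_P\zeta^2\,d\mu>0 .
\]
By \eqref{lap},
\begin{equation}\label{lap2}
\Delta\zeta=-4\zeta(1-n_y^2)+O\bigl(\zeta^2(1-n_y^2)+|\nabla\zeta|^2\bigr).
\end{equation}
Multiplying by $\zeta$ and integrating, we find $\int_P|\nabla\zeta|^2=(4+O(h))\beta I$. The Poincar\'e inequality in $y$ now gives
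\[
I-\int_0^\Lambda Z^2\le\frac{\beta}{\pi^2}\int_P(\partial_y\zeta)^2d\mu\le\frac\beta{\pi^2}\int_P\cos^2z\,|\nabla\zeta|^2=\frac{2+O(h)}{\ell^2}I\le\frac23I .
\]
Hence $I\le3h\int|Z|$.

Next integrate \eqref{lap2} over the part of $P$ preceding a level arc of $s$, and then over all of $P$. This gives
\[
\frac1\beta\int_0^\beta\cos^2z\,\partial_s\zeta\,dy=4W(s)+O(I),\qquad W(\Lambda)=O(I).
\]
By Lemma \ref{mono}(iii), $\zeta$ is increasing in $s$. So $W$ is concave and, as measures, $-W''=Z'\ge(8-Ch)W-CI$. Testing against $\chi=\sin(\pi s/\Lambda)$ yields
\[
\Bigl(8-Ch-\frac{\pi^2}{\Lambda^2}\Bigr)\int_0^\Lambda\chi W\le CI .
\]
By concavity $\int\chi W\ge c\int|W'|-CI\ge(c/(3h)-C)I$. Therefore $8-\pi^2/\Lambda^2\le Ch$. The last assertion follows from the first inequality in \eqref{Llower}.
\end{proof}

\section{The linearized operator}

The $\Gamma$-invariant normal variations of $\Sigma$ are governed by the form
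\[
Q(u):=\int_P|\nabla u|^2-(|A|^2+2)u^2,\qquad u\in H^1(P).
\]

\begin{prop}[Index and nullity]\label{index}
Fix $N\ge2$ and $c>0$. For every large integer $m$ and every $(N,m,m)$-stacking with $h\le e^{-cm^2}$, the form $Q$ has index $N$ and nullity $0$.
\end{prop}

It suffices to prove this along a subsequence of any sequence of such stackings with $m\to\infty$. We fix such a sequence and keep the notation of Proposition \ref{struct}. Now $a=b=\pi/(\sqrt2m)$, we write $F$ for $F_*$, and constants may depend on $N$. A quantity is \emph{negligible} if it is $O(e^{-c'm^2})$ for some $c'>0$, as $h$ and $F$ are.

The components $P'_i$ of $P'$ are graphs of small slope over a square with one or two small, nearly round quarter discs removed. So they satisfy the scale-invariant Poincar\'e, Sobolev, and trace inequalities uniformly in $m$. We write $\bar v_i$ for the mean of a function $v$ over $P'_i$ with respect to $d\xi_1d\xi_2$.

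\subsection*{Balancing}
We first show that an arbitrary solution obeys, to leading order, the balancing conditions of \cite{W}. Their interpretation through the Laplacian of a path appears in \cite{Pi}.

\begin{lemma}[Balancing]\label{bal}
Put $L:=\log(a/F)$. Along a subsequence the following hold.
\begin{enumerate}[(i)]
\item $F/C\le\tau_i\le F$, \ $h^2\le CaF$, \ and \ $\|\nabla\zeta\|_{L^2(P)}+\|\zeta\|_{L^6(P')}\le Cm^2F$.
\item $\pi/(4La^2)\to\lambda$, where $\lambda\,(2-2\cos(\pi/N))=4$.
\item $\int_{P'}|\nabla\zeta|^4\le\eps_TF^2$ for large $m$.
\end{enumerate}
\end{lemma}

\begin{proof}
The flux of $\zeta$ through $K_i$ is $\Phi_i=(\pi/2+o(1))\tau_i$, and looking at the level of the waist we see that $\tau_i\le F$. Integrating \eqref{slope} along the sheets then gives $h\le C\sqrt{aF}$. By \eqref{lap},
\begin{equation}\label{lap3}
\Delta\zeta+4\zeta=O(|\nabla\zeta|^2+|\zeta|^3).
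\end{equation}
Hence $\|\nabla\zeta\|_2^2=(4+o(1))\|\zeta\|_2^2$ and $F\le\int_P|\Delta\zeta|\le Ca\|\zeta\|_2$. The cores have area $O(F^2)$ for fixed $T$, so they contribute $o(\|\zeta\|_2)$ to $\|\zeta\|_2$. By the Poincar\'e inequality so does $\zeta-\bar\zeta_i$ on $P_i'$. With $Z:=\max|\bar\zeta_i|$ we conclude that $\|\zeta\|_2+\|\nabla\zeta\|_2\le CaZ$ and $F\le Ca^2Z$.

Pass to a subsequence on which $\bar\zeta_i/Z\to\mu_i$. The $\mu_i$ are nondecreasing, because the sheets are ordered. Integration of \eqref{lap3} gives $\Phi_i-\Phi_{i-1}=-4a^2\bar\zeta_i+o(a^2Z)$, where $\Phi_0=\Phi_N=0$. Thus $\sum\mu_i=0$ and
\[
\frac{\Phi_i}{a^2Z}\to\phi_i:=-4\sum_{j\le i}\mu_j>0\qquad(0<i<N).
\]
So $\tau_i$, $F$, and $a^2Z$ are comparable, and (i) follows.

Let $U(\rho)$ be the mean of the upper or lower sheet of the $i$th neck over the quarter circle of radius $\rho\le a/2$ about the vertex of this neck. By \eqref{slope} the flux of $\zeta$ across that curve is
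\[
\tfrac\pi2\rho\,U'(\rho)+O\bigl(F\sqrt{F/\rho}+h\sqrt{F\rho}\bigr).
\]
By \eqref{lap3} it is also $\pm\Phi_i+O(F\rho/a)+o(F)$. Moreover $U(a/2)$ differs from the mean over the sheet by $O(\|\nabla\zeta\|_2)=o(Z)$. Integrating against $d\rho/\rho$ on both sheets we get
\[
\bar\zeta_{i+1}-\bar\zeta_i=(4/\pi+o(1))L\Phi_i+o(Z).
\]
Since $\mu_N>\mu_1$, the ratio $\pi/(4La^2)$ has a limit $\lambda\in(0,\infty)$, and $\phi_i=\lambda(\mu_{i+1}-\mu_i)$. Hence $\lambda(2\phi_i-\phi_{i-1}-\phi_{i+1})=4\phi_i$ with $\phi_0=\phi_N=0$. A positive eigenvector belongs to the lowest eigenvalue, which proves (ii).

On a component of $\{r'\le\rho\le2r'\}$, with $r'/F$ large, \eqref{slope} bounds the oscillation of $\zeta$ by $C\sqrt{Fr'}$. By the coarea formula $\int|\nabla\zeta|^2\le CF\sqrt{Fr'}$ there, and so $\int|\nabla\zeta|^4\le CF^2\sqrt{F/r'}$. Summing over dyadic $r'$ gives $\int_{\rho\ge R_0F}|\nabla\zeta|^4\le CF^2/\sqrt{R_0}$ for large $R_0$. Take $R_0$ to be a small fixed multiple of $\cosh T$. By (i) the rest of $P'$ then lies in the sheets of Proposition \ref{struct}(i), so it has slope $o(1)$ and area $O(R_0^2F^2)$. This proves (iii).
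\end{proof}

\subsection*{The vertical field}
Let $w:=n_z$. Differentiate $w=\langle\bar\nabla z,\nu\rangle$ twice, where $\bar\nabla$ is the ambient connection. With $A=\bar\nabla\nu$, the Codazzi equation and the identity $\bar\Delta z=-2\tan2\zeta$ give
\[
\Lcal w=2\langle A,\bar\nabla^2z\rangle-\bar\nabla^3z(\nu,\nu,\nu)-4\tan^2(2\zeta)\,w .
\]
In particular $|\Lcal w|\le C(1+|A|)$, so $\Lcal w$ is bounded in $L^2(P)$ by the Gauss--Bonnet theorem. The right-hand side equals $4w$ on $\T$. Where $\rho\ge h^{1/4}$ the sheets have $C^2$ norm $O(h^{1/2})$ by interior estimates, and the remaining region has area $O(h^{1/2})$. By H\"older's inequality,
\begin{equation}\label{Lw}
\|\Lcal w-4w\|_{L^{3/2}(P)}\ \text{ is negligible.}
\end{equation}

\begin{proof}[Proof of Proposition \ref{index}]
By Proposition \ref{struct} the function $w$ has $N$ nodal domains $\Omega$. By \eqref{Lw} its restriction to each satisfies $Q=-\int_\Omega w\Lcal w=-(4+o(1))a^2$. So the index is at least $N$. It remains to find a subspace of codimension at most $N$ on which $Q$ is positive definite. We fix $T$ large and then take $m$ large.

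For $u\in H^1(P)$ write $u=wv$ on $P'$. Let $\partial'K_i$ be the two arcs along which $K_i$ meets $P'$, with conormal $\eta$ pointing out of $K_i$. Integration by parts gives
\begin{equation}\label{split}
Q(u)=\sum_iq_i(u)+\int_{P'}\bigl(w^2|\nabla v|^2-v^2w\Lcal w\bigr),
\end{equation}
where
\[
q_i(u):=\int_{K_i}\bigl(|\nabla u|^2-(|A|^2+2)u^2\bigr)-\int_{\partial'K_i}\frac{\partial_\eta w}w\,u^2 .
\]

\emph{Step 1: the cores.}
Identify $K_i$ with $K:=[-T,T]\times[0,\pi/2]$ by Proposition \ref{struct}(ii). Then $(\zeta-\zeta_i)/\tau_i\to t$ and $w\to\pm\tanh t$ smoothly. We write the formulas for the sign $+$; on the other cores one changes the signs of $w$ and $u$. The forms $q_i$ converge in norm on $H^1(K)$ to
\[
q(u)=\int_K\bigl(u_t^2+u_\theta^2-2\sech^2t\,u^2\bigr)\,dt\,d\theta-\frac2{\sinh2T}\int_{t=\pm T}u^2\,d\theta .
\]
Also, with a constant depending on $T$,
\begin{equation}\label{qw}
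|q_i(w,u)|=\Bigl|\int_{K_i}u\,\Lcal w\Bigr|\le CF\|u\|_{H^1(K)} .
\end{equation}

On the modes $\cos2n\theta$ with $n\ge1$ the form $q$ is positive. On functions of $t$ it has the null function $\tanh t$, which has one zero. So $q$ has index $1$ and nullity $1$. As $T$ is large, $q$ is negative on some function vanishing at $t=\pm T$. On the $q$-orthogonal complement $V_0$ of that function $q$ is nonnegative, with kernel $\R\tanh t$. Fix a closed complement $V$ of this kernel in $V_0$. Then $q$ is coercive on $V$.

Write $[v]$ for the mean of $v$ over $t=T$ minus its mean over $t=-T$. The dilation Jacobi field $d:=t\tanh t-1$ satisfies
\begin{equation}\label{qd}
q(d,u)=\tfrac\pi2\,[u\coth t],\qquad q(d)=\pi(T-\coth T).
\end{equation}
In particular $d\in V_0$, and the Cauchy--Schwarz inequality gives $[u\coth t]^2\le(4T/\pi)\,q(u)$ on $V$.

\emph{Step 2: coercivity in codimension $N+1$.}
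Let $\Hcal$ consist of those $u$ for which $u|_{K_i}=c_iw+u_i^\perp$, with $c_i\in\R$ and $u_i^\perp\in V$, for each $i$, and for which
\[
\sum_i\bar v_i=0=\sum_i\bar v_i\cos\frac{(2i-1)\pi}{2N}.
\]
This subspace has codimension at most $N+1$. On it put
\[
\|u\|_*^2:=\int_{P'}|\nabla v|^2+\sum_iq(u_i^\perp).
\]
On $\partial'K_i$ we have $v-c_i=u_i^\perp/w$, which is $O(\|u\|_*)$ in $L^2(d\theta)$ for fixed $T$. By Step 1 the jump across $K_i$ satisfies
\begin{equation}\label{jump}
|[v]_i|\le2\sqrt T\,\|u\|_* .
\end{equation}

The two annular sectors between $K_i$ and $\rho=a/2$ have total conformal length $(2+o(1))L$. Applying the Cauchy--Schwarz inequality to the means of $v$ over quarter circles, and trace inequalities at the ends of the sectors, we obtain
\[
\sum_i(\bar v_{i+1}-\bar v_i)^2\le(1+\eps_T)\frac{4L}\pi\|u\|_*^2 .
\]
The vector $(\bar v_i)$ is orthogonal to the first two eigenvectors of the Laplacian of the path on $N$ vertices. For $N=2$ it vanishes. For $N\ge3$ the next eigenvalue is $2-2\cos(2\pi/N)\ge2\,(2-2\cos(\pi/N))$. So Lemma \ref{bal}(ii) gives $8a^2\sum\bar v_i^2\le(1+\eps_T)\|u\|_*^2$. With the Poincar\'e, Sobolev, and trace inequalities it follows that
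\[
\int_{P'}v^2\le\tfrac17\|u\|_*^2,\qquad\|v\|_{L^6(P')}+\max_i|c_i|\le Cm\|u\|_* .
\]
Now \eqref{Lw}, \eqref{split}, and \eqref{qw} yield
\begin{equation}\label{coer}
Q(u)\ge\bigl(1-\tfrac47-\eps_T\bigr)\|u\|_*^2\ge\tfrac13\|u\|_*^2\qquad(u\in\Hcal).
\end{equation}

\emph{Step 3: the remaining direction.}
The variation which spreads the sheets apart is neutral to leading order, and its sign is decided by the dilation of the necks. Put $\kappa:=T/(T-\coth T)$ and define
\[
u_0:=w\zeta\ \text{ on }P',\qquad u_0:=w\zeta+\tau_i(\kappa d-t\tanh t)\ \text{ on }K_i .
\]
The correction vanishes at $t=\pm T$, so $u_0\in H^1(P)$. On $K_i$ we have $u_0=\zeta_iw+\tau_i(\kappa d+o(1))$ in $C^1$, and $\zeta_i^2\le h^2=o(F)$. By \eqref{qw} and \eqref{qd}, for $u\in\Hcal$,
\begin{equation}\label{core0}
q_i(u_0,u)=\tfrac\pi2\kappa\tau_i[v]_i+o(F\|u\|_*),\qquad q_i(u_0)=\pi\kappa T\tau_i^2+o(F^2).
\end{equation}

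On $P'$ we use $w^2=1-|\nabla\zeta|^2$ and integrate by parts:
\[
\int_{P'}\bigl(w^2\nabla\zeta\cdot\nabla v-\zeta v\,w\Lcal w\bigr)=-\sum_i\int_{\partial'K_i}v\,\partial_\eta\zeta-\int_{P'}|\nabla\zeta|^2\,\nabla\zeta\cdot\nabla v-\int_{P'}(\Delta\zeta+\zeta w\Lcal w)\,v .
\]
By Lemma \ref{bal}(iii) the middle term is at most $\eps_TF\|u\|_*$ in absolute value. For the last term note that
\[
\bigl\||\nabla\zeta|^2\bigr\|_{L^{3/2}(P')}^3\le\int_{P'}|\nabla\zeta|^2\int_{P'}|\nabla\zeta|^4\le Cm^4F^4 .
\]
Together with \eqref{lap3}, \eqref{Lw}, and the $L^6$ bounds for $\zeta$ and $v$, this shows that the last term is a negligible multiple of $F\|u\|_*$. Finally
\[
\int_{\partial'K_i}v\,\partial_\eta\zeta=c_i\int_{K_i}\Delta\zeta+\int_{\partial'K_i}(v-c_i)\,\partial_\eta\zeta=\tfrac\pi2\tau_i[v]_i+o(F\|u\|_*).
\]
The same estimates hold for $v=\zeta$, with $\zeta_i$ in place of $c_i$ and $F$ in place of $\|u\|_*$. In that case $[\zeta]_i=(2T+o(1))\tau_i$.

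We add these contributions to \eqref{core0}. Since $1\le T(\kappa-1)\le2$, the bound \eqref{jump} and Lemma \ref{bal}(i) give
\begin{align*}
|Q(u_0,u)|&\le\tfrac\pi2(\kappa-1)\sum_i\tau_i|[v]_i|+\eps_TF\|u\|_*\le\eps_TF\|u\|_*,\\
Q(u_0)&\ge\pi T(\kappa-1)\sum_i\tau_i^2-\eps_TF^2\ge c_0F^2,
\end{align*}
with $c_0>0$ independent of $T$. For large $T$ these inequalities and \eqref{coer} show that $Q(u+\vartheta u_0)>0$ for all $(u,\vartheta)\in\Hcal\times\R$ other than $(0,0)$. So $u_0\notin\Hcal$, and $Q$ is positive definite on $\Hcal\oplus\R u_0$, which has codimension at most $N$.
\end{proof}

\section{The main theorem}

\begin{theorem}[The main theorem]\label{main}
Let $N\ge2$ be an integer and let $\sqrt2N<k\le\ell$ be real numbers satisfying \eqref{cond}. Then there is a monotone stacking whose height satisfies \eqref{gapest}.
\end{theorem}

\begin{proof}
Let $m\ge\ell$ be a large integer. Choose a smooth path $(k_p,\ell_p)$, $0\le p\le1$, from $(m,m)$ to $(k,\ell)$, with both entries nonincreasing and $k_p\le\ell_p$. Condition \eqref{cond} holds along the path, because $\delta$ and $\Xi$ are smallest at $p=1$. Rescaling $x$ and $y$, we regard the corresponding metrics as a smooth family $g_p$ on one manifold $M$. Let $\Mcal$ be the set of pairs $(p,\Sigma)$ such that $\Sigma$ is a monotone stacking for $g_p$ with $h<h_*(p)$.

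\emph{Compactness.}
The surfaces in $\Mcal$ have genus $N$ and lie in $\{|\zeta|\le1/80\}$. Their areas are bounded, by \eqref{area} and \eqref{prelim}. We use the compactness theorem of Choi and Schoen \cite{CS}, in its version for varying metrics \cite{Wh1}: closed connected embedded minimal surfaces of bounded area and genus, which lie in a fixed compact set and are minimal for smoothly convergent metrics, subconverge smoothly with multiplicity one provided the limit metric has positive Ricci curvature. (Higher multiplicity would make the limit, or its two-sided double cover, stable.)

A limit of elements of $\Mcal$ is therefore a stacking with $J_x\ge0$ where $0<x<\alpha$. If $J_x$ vanished identically, the limit would be invariant under rotation in $x$ and so a torus. Hence $J_x>0$ there by the maximum principle. (The set $\Sigma\cap\{0<x<\alpha\}$ is connected, being made of two copies of $P$.) The same holds for $J_y$, so the limit is monotone. It has $h\le h_*$, and so $h<h_*$ by Proposition \ref{gap}. Thus $\Mcal$ is compact.

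By the Hopf lemma $J_x$ and $J_y$ have nonzero normal derivatives along their zero sets. So $\Mcal$ is also open in the set of all pairs $(p,\Sigma)$ with $\Sigma$ a $\Gamma$-invariant embedded $g_p$-minimal surface.

\emph{The fiber over $p=0$.}
For large $m$ this fiber is not empty. Indeed $h_*(0)$ is of order $1/m$, so the surface of \eqref{input} has $h<h_*(0)$, and it is monotone by Corollary \ref{cons}. By Propositions \ref{gap} and \ref{index}, every element of the fiber is nondegenerate, with index $N$, among $\Gamma$-invariant variations.

\emph{The degree.}
We now follow White's argument \cite{Wh2}, giving the equivariant details. Suppose the fiber over $p=1$ is empty. By compactness there are $\Gamma$-invariant functions $\varphi_1,\dots,\varphi_n$ on $M$ whose restrictions project onto the invariant kernel of $\Lcal$ at every point of $\Mcal$. For $c\in\R^n$ consider the invariant surfaces whose $g_p$-mean curvature is $\sum c_i\varphi_i$. By the implicit function theorem the solutions $(c,p,\Sigma)$ near $\{0\}\times\Mcal$ form a manifold of dimension $n+1$, with boundary at $p=0$. Its fiber over $c=0$ is the compact set $\Mcal$.

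Restrict to a compact neighborhood of $\Mcal$ in this manifold and choose, by Sard's theorem, a small regular value of $c$. The fiber over it is a compact curve. The endpoints of this curve are the perturbations of the elements of $\Mcal$ over $p=0$. There is at least one endpoint, and all are nondegenerate with index $N$.

At each point of the curve, the tangent line is the kernel of a surjection $(u,\dot p)\mapsto\mathcal Au+\dot pf$, where $\mathcal A$ is $-\Delta$ plus a potential, acting on invariant functions. Let $E$ be the sum of the eigenspaces of $\mathcal A$ below some positive number. Orthogonal projection gives a surjection $E\oplus\R\to E$ with isomorphic kernel, and thereby an orientation of the tangent line. Enlarging $E$ adds only positive eigenvalues and does not change this orientation, so it is continuous along the curve. Where $\mathcal A$ is invertible, the sign of $\dot p$ on a positive tangent vector is the sign of $\det\mathcal A|_E$, namely $(-1)^{\mathrm{index}}$. At the two ends of an arc that starts and finishes at $p=0$ these signs are opposite. This is impossible, since both ends have index $N$.

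So $\Mcal$ has an element over $p=1$, and it satisfies \eqref{gapest} by Proposition \ref{gap}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
Lift the surface of Theorem \ref{main} to $\Sph^3$. Its distance from $\T$ is at most $h\le\sqrt{2\Xi}\,e^{-\delta\Xi/9}$. If $\ell\ge k\ge9N$, then $\delta>0.84$, so $\delta\Xi>68$, while $20(3+\log(1/\delta))<64$. Thus \eqref{cond} holds.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
The lifted surface consists of $4k\ell$ copies of $P$, and $4k\ell ab=2\pi^2$. So the first part is contained in Corollary \ref{cons} and Proposition \ref{sharp}. Under the hypotheses of the second part, $\delta$ is eventually bounded below by a positive constant and $\Xi\to\infty$. Then \eqref{cond} holds for large $j$, and the distance bound of Theorem \ref{A} tends to $0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C}]
The $k_j$ are integers and $\sqrt2N$ is not. So the conditions $\liminf k_j\ge\sqrt2N$ and $\liminf k_j>\sqrt2N$ are both equivalent to $k_j>\sqrt2N$ for all large $j$. Also $k_j\ell_j\to\infty$, because the pairs are distinct.

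If the condition holds, Theorem \ref{B} provides stackings with $h\to0$, and by Proposition \ref{struct}(i) they converge as varifolds to $\T$ with multiplicity $N$. Conversely, varifold convergence implies $h\to0$ by the monotonicity formula, and Theorem \ref{B} gives the condition.
\end{proof}

\begin{thebibliography}{99}

\bibitem{CS} H.~I. Choi and R. Schoen, \emph{The space of minimal embeddings of a surface into a three-dimensional manifold of positive Ricci curvature}, Invent. Math. \textbf{81} (1985), 387--394.

\bibitem{CW} H.~I. Choi and A.-N. Wang, \emph{A first eigenvalue estimate for minimal hypersurfaces}, J. Differential Geom. \textbf{18} (1983), 559--562.

\bibitem{ChS} A.~C.-P. Chu and D. Stern, \emph{Minimal surface doublings and electrostatics for Schr\"odinger operators}, arXiv:2509.18630.

\bibitem{KM1} N. Kapouleas and P. McGrath, \emph{Generalizing the Linearized Doubling approach, I: General theory and new minimal surfaces and self-shrinkers}, Camb. J. Math. \textbf{11} (2023), 299--439; arXiv:2001.04240.

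\bibitem{KM2} N. Kapouleas and P. McGrath, \emph{New minimal surface doublings of the Clifford torus and contributions to questions of Yau}, arXiv:2411.00613.

\bibitem{KY} N. Kapouleas and S.-D. Yang, \emph{Minimal surfaces in the three-sphere by doubling the Clifford torus}, Amer. J. Math. \textbf{132} (2010), 257--295.

\bibitem{Ke} D. Ketover, \emph{Flipping Heegaard splittings and minimal surfaces}, arXiv:2211.03745.

\bibitem{KMN} D. Ketover, F.~C. Marques, and A. Neves, \emph{The catenoid estimate and its geometric applications}, J. Differential Geom. \textbf{115} (2020), 1--26.

\bibitem{MPR} W.~H. Meeks III, J. P\'erez, and A. Ros, \emph{Properly embedded minimal planar domains}, Ann. of Math. \textbf{181} (2015), 473--546.

\bibitem{MR} W.~H. Meeks III and H. Rosenberg, \emph{The uniqueness of the helicoid}, Ann. of Math. \textbf{161} (2005), 727--758.

\bibitem{Os} R. Osserman, \emph{A Survey of Minimal Surfaces}, 2nd ed., Dover, New York, 1986.

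\bibitem{Pi} A. Pigazzini, \emph{Yau's conjecture for the stacked Clifford tori of Wiygul}, arXiv:2609.07423.

\bibitem{Wh1} B. White, \emph{Curvature estimates and compactness theorems in 3-manifolds for surfaces that are stationary for parametric elliptic functionals}, Invent. Math. \textbf{88} (1987), 243--256.

\bibitem{Wh2} B. White, \emph{The space of minimal submanifolds for varying Riemannian metrics}, Indiana Univ. Math. J. \textbf{40} (1991), 161--200.

\bibitem{W} D. Wiygul, \emph{Minimal surfaces in the $3$-sphere by stacking Clifford tori}, J. Differential Geom. \textbf{114} (2020), 467--549; arXiv:1502.07420.

\end{thebibliography}

\end{document}
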